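\documentclass[12pt]{amsart}
\usepackage[marginratio=1:1,scale=0.75]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\BZ}{\mathbb Z}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BF}{\mathbb F}
\newcommand{\CA}{\mathcal A}
\newcommand{\CD}{\mathcal D}
\newcommand{\CH}{\mathcal H}
\newcommand{\CL}{\mathcal L}
\newcommand{\CO}{\mathcal O}
\newcommand{\CV}{\mathcal V}
\newcommand{\bK}{\mathbf K}
\newcommand{\bG}{\mathbf G}
\newcommand{\Cr}{\mathsf{Cr}}
\newcommand{\RG}{R\Gamma}
\newcommand{\vt}{\vartheta}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
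\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ad}{ad}

\title{$P^5=1$ via Hecke correspondences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $J$ be the Jacobian of a family of smooth curves with a theta characteristic and a framed point. We show that Mukai's action of $\SL_2(\BZ)$ on the $K$-theory of $J$ extends, after adjoining two variables, to the group of plane Cremona transformations generated by $\SL_2(\BZ)$ and a map $P$ of order five. The action is defined over $\BZ$, and it yields a Lefschetz decomposition of the $K$-theory of $J$ with integer coefficients. For a single curve, or a family of spectral curves, we also show that all birational symplectic transformations of a $2m$-dimensional torus act on the rational $K$-theory of $J^m$. For $m=1$ this integrates the action of Hamiltonian vector fields on the plane.
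\end{abstract}

\maketitle

\section{Introduction}

\subsection{Symmetries of Jacobians}\label{ssec:intro}
Let $J$ be the Jacobian of a smooth projective curve. Mukai \cite{Mu1} found that the Fourier transform and the theta bundle generate an action of $\SL_2(\BZ)$ on the Grothendieck group $K(J)$. Polishchuk \cite{Po1} found a much larger symmetry of $K(J)_\BQ$, namely the polynomial Hamiltonian vector fields on the plane which vanish at the origin. Hausel, Mellit, Minets and Schiffmann \cite{HMMS} made the Lie algebra $\CH_2$ of all polynomial Hamiltonian vector fields act on $H^*(M)[x,y]$, for $M$ a moduli space of Higgs bundles, and derived the $P=W$ conjecture from this action.

The last two results concern Lie algebras and need rational coefficients. One may ask which group lies behind them, and whether it acts over $\BZ$. We answer this question for Jacobians of smooth curves: it is a Cremona group.

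Let $B$ be a connected regular scheme, quasi-projective over a field or over $\BZ$. Let $\pi:C\to B$ be a smooth projective family of geometrically connected curves of genus $g\geq 1$, with canonical bundle $\omega$. We fix a line bundle $\vt$ with $\vt^2\cong\omega$ and a section $p$ such that $p^*\vt$ is trivial. For a curve over an algebraically closed field these data always exist. Let $J=\Pic^0(C/B)$, and let $\CL$ be the universal line bundle on $C\times J$, trivial along $p$. All products are taken over $B$.

The group $\CA=K(J\times J)$ is a ring under convolution. It acts on $K(J)$, and it contains the Fourier transform $\Phi$ and the operators of multiplication by elements of $K(J)$. Consider the Picard class and the generating series of its exterior powers:
\[
\CV=\RG(C,\CL\vt)\in K(J),\qquad e(u)=\sum_{n\geq0}u^n\Lambda^n\CV .
\]
This series is a polynomial in $u/(1+u)$. Put $\delta=\det R\pi_*\vt$ and $\lambda=\det\pi_*\omega$.

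Let $R$ be obtained from $\BZ[x,y]$ by inverting the polynomials with coprime coefficients. No prime number is inverted, and $K(J)$ embeds into $K(J)\otimes R$. Let $\Cr\subset\Aut(R)$ be generated by the group $\SL_2(\BZ)$ of monomial substitutions and by the substitution
\[
\sigma_P:(x,y)\mapsto \bigl(y,(1+y)/x\bigr).
\]
The group $\Cr$ was introduced by Usnich \cite{Us} and surjects onto Thompson's group $T$. Together with the torus, it generates the group of all complex birational maps preserving $d\log x\wedge d\log y$, see \cite{Bl}. The sequence
\begin{equation}\label{eq:recurrence}
x_1=x,\qquad x_2=y,\qquad x_{n-1}x_{n+1}=1+x_n
\end{equation}
has period five, and $\sigma_P(x_n)=x_{n+1}$.

\begin{thmx}\label{thm:A}
In $\CA\otimes R$ we have
\begin{equation}\label{eq:main}
\Phi^{-1}e(x_1)\,\Phi^{-1}e(x_2)\,\Phi^{-1}e(x_3)\,\Phi^{-1}e(x_4)\,\Phi^{-1}e(x_5)=\delta^2\lambda^2 .
\end{equation}
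Up to multiplication by line bundles from $B$, the group $\Cr$ acts semilinearly on $K(J)\otimes R$. Here $\SL_2(\BZ)$ acts through Mukai's operators, and $\sigma_P$ acts by $P=\Phi^{-1}e(y)\,\sigma_P$.
\end{thmx}

Over a field this is an honest action. In \cite{HMMS} the perverse filtration is read off from $\mathfrak{sl}_2\subset\CH_2$. Theorem~\ref{thm:A} provides an integral replacement for the Cartan subalgebra and the Weyl group of this $\mathfrak{sl}_2$.

\begin{thmx}\label{thm:B}
There are finitely many orthogonal idempotents $\pi_k\in\CA$, $k\in\BZ$, with sum $1$, and a unit $w\in\CA$ such that $w\pi_kw^{-1}=\pi_{-k}$. Under assumption \eqref{eq:flat} below, in particular over a field, one unit of $\CA_\BQ$ conjugates each $\pi_k$ to the Deninger--Murre projector onto $h^{g-k}(J)$.
\end{thmx}

\subsection{The strategy}
We regard $K(J)[x^{\pm1},y^{\pm1}]$ as the $K$-theory of the Picard stack, with $x$ recording the weight and $y$ the degree. Let $E$ be the operator of multiplication by $\sum_n\Lambda^n\RG(L\vt)$. The rank of $\RG(L\vt)$ grows with the degree of $L$, and for this reason $E$ is semilinear over the birational map $y\mapsto y(1+x)$.

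The Fourier conjugate $E'$ of $E$ is a sum of Hecke correspondences along all effective divisors. Comparing $\RG(L\vt)$ with $\RG(L\vt(-D))$ gives a five-term relation $EE'=E'E''E$ (Section~\ref{sec:hecke}). Serre duality and Mukai's relations then give all the relations in Blanc's presentation of $\Cr$ (Section~\ref{sec:cremona}). For Theorem~\ref{thm:B} we conjugate a torus by $P^2$ and evaluate at a fixed point, where $P^5=1$ makes the poles cancel (Section~\ref{sec:lefschetz}).

\subsection{The algebra $\CH_{2m}$}
Consider the following assumption:
\begin{equation}\label{eq:flat}
B\text{ is smooth over a field, and }c_1(\omega)^2=0\text{ in }\mathrm{CH}^2(C)_\BQ. \tag{$*$}
\end{equation}
It holds for a single curve. It also holds for the family of smooth spectral curves of degree $r$ in $T^*X$, marked by a point above a fixed point of a curve $X$ of genus at least two. In that case $\omega$ is pulled back from $\omega_X^r$, and $\vt$ can be pulled back from $X$ too.

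Let $\CH_{2m}^+$ be the Lie algebra of polynomial Hamiltonian vector fields in $2m$ variables which vanish at the origin. Let $\BF$ be the field of rational functions in $2m$ variables over a field of constants of characteristic zero. We view it as the function field of a torus, with the Poisson bracket given by the standard invariant symplectic form.

\begin{thmx}\label{thm:C}
Assume \eqref{eq:flat}. For every $m\geq1$ the Lie algebra $\CH^+_{2m}$ acts on $K(J^m)_\BQ$ by correspondences. The group of all Poisson automorphisms of $\BF$ over its constants acts semilinearly on $K(J^m)\otimes\BF$. For $m=1$ this extends the action of Theorem~\ref{thm:A}.
\end{thmx}

For $m=1$ the Lie algebra action is due to Polishchuk \cite{Po1,Po2}. Our construction of it borrows the polynomiality argument of \cite[\S6]{HMMS}; the same device appears in Billig's theory of jet modules \cite{Bi}.

\subsection{Some remarks}
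(1) We only treat smooth curves. The natural goal is an integral Cremona action for the whole Hitchin system, including singular spectral curves, and we do not reach it. In particular, our results do not contain those of \cite{HMMS}.

(2) The five-term relation is modeled on that of the quantum dilogarithm \cite{FK}, and $P$ is an analogue of the operator of order five in \cite{Go}. Related ideas are the dilogarithms on self-dual groups of \cite{AK}, the five-term relation for Macdonald operators of \cite{GM}, and the study of abelian mirror symmetry through symmetric powers of a curve in \cite{BF}.

(3) On the cohomology of a single Jacobian, \eqref{eq:main} reduces to the elementary identity
\[
\prod_{i=1}^5\begin{pmatrix}x_i/(1+x_i)&-1\\1&0\end{pmatrix}=1
\]
in $\SL_2$. In $K$-theory it does not. A cubic Hamiltonian acts by a multiple of the Fourier transform of the first Beauville component of the Ceresa cycle, which is non-zero for a very general curve of genus at least three \cite{Ce}.

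(4) The integral statement depends on the curve. In cohomology, $c_{g-1}(-\CV)$ is the minimal class. This class is not algebraic on a very general principally polarized abelian variety of dimension at least four \cite{EGS}, so no analogue of $\CV$ exists there.

\section{$K$-theoretic prerequisites}

A \emph{test scheme} is a smooth quasi-projective $B$-scheme $T$. For $S$ smooth and projective over $B$ we write $\int_S:K(S\times T)\to K(T)$ for the pushforward. It commutes with pullback along every map of test schemes. For a line bundle $L$ on $C\times T$ we put $\RG(L)=\int_CL$ and $L_p=p^*L$. Note that $\CO(p)_p\cong\vt_p^{-2}$ is trivial.

The ring $\CA$ acts on $K(J\times T)$, faithfully if $T=J$. Our hypotheses are stable under the base change $J\to B$. So to prove an identity in $\CA$ for all families, it suffices to prove it for the operators on $K(J)$. We use this without further mention.

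\subsection{Determinants}
Put $\CD(L)=\det\RG(L\vt)$, so that $\CD(\CO)=\delta$. The Deligne pairing \cite{De} is symmetric and bimultiplicative, and satisfies
\begin{equation}\label{eq:deligne}
\langle L,M\rangle\cong\delta\,\CD(LM)\,\CD(L)^{-1}\CD(M)^{-1}.
\end{equation}
We also have $\langle L,\CO(p)\rangle\cong L_p$, and $\langle L,\pi^*N\rangle\cong N^{\deg L}$ for a line bundle $N$ on $T$.

For a relative effective divisor $D$, let $L^{[D]}$ be the pushforward of $L|_D$ to $T$, and put $\eps(D)=\det\vt^{[D]}$. Then \eqref{eq:deligne} gives
\begin{equation}\label{eq:eps}
\begin{aligned}
\det(L\vt)^{[D]}&=\CD(L)\,\CD(L(-D))^{-1}=\eps(D)\langle L,\CO(D)\rangle,\\
\eps(D_1+D_2)&=\eps(D_1)\eps(D_2)\langle\CO(-D_2),\CO(D_1)\rangle.
\end{aligned}
\end{equation}

\subsection{The Fourier transform}
We represent points of $J$ by line bundles trivial along $p$, and write classes on $J$ as functions of a point. The Deligne pairing is a Poincar\'e bundle on $J\times J$, and we set $(\Phi v)(L)=\int_{M\in J}\langle L,M\rangle v(M)$. A change of variables gives
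\begin{equation}\label{eq:translation}
\int_{M\in J}\langle L,M\rangle\, v(MN^{-1})=\langle L,N\rangle\,(\Phi v)(L).
\end{equation}
Let $\iota$ be the pullback by $L\mapsto L^{-1}$, and abbreviate $\CD(\CL)=\det\CV$ to $\CD$. Serre duality says that
\begin{equation}\label{eq:serre}
\CV^\vee=-\iota(\CV).
\end{equation}
In particular $\iota$ commutes with $\CD$. It also commutes with $\Phi$.

\begin{prop}[Mukai]\label{prop:mukai}
We have $\Phi^2=(-1)^g\lambda^{-1}\iota$ and $(\CD\Phi)^3=\delta^2\lambda^{-2}$.
\end{prop}
\begin{proof}
The first identity is the inversion formula for abelian schemes \cite[Thm.~1.1]{Mu2}. We prove the second in order to fix the constant.

The bundle $\CD^{-1}$ is a principal polarization, and its canonical section is non-zero on every fiber. Hence $\int_J\CD^{-1}=1$, and by Serre duality $\gamma:=\int_J\CD=(-1)^g\lambda^{-1}$. From \eqref{eq:deligne} we get
\[
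\Phi(\CD)=\delta\gamma\,\CD^{-1},\qquad (\CD\Phi\CD v)(L)=\delta\int_{M\in J}\CD(LM)\,v(M).
\]
Apply $\Phi$ to the second formula and use \eqref{eq:translation}. The result is $\Phi\CD\Phi\CD=\delta^2\gamma\,\CD^{-1}\Phi\iota$. Therefore $(\CD\Phi)^3=\delta^2\gamma\,\Phi^2\iota=\delta^2\lambda^{-2}$.
\end{proof}

\subsection{The Picard class}
Write $\Lambda_u=\sum u^n\Lambda^n$. For a class $\alpha$ of rank zero we have $\Lambda_u\alpha=\sum_k\gamma^k(\alpha)\,(u/(1+u))^k$, and the sum is finite because the $\gamma$-filtration is finite. Applying this to $\pm\CV$, we see that $e(u)$ is a unit of $K(J)[u,(1+u)^{-1}]$.

For a vector bundle $A$ of rank $r$ we have $\Lambda_uA=u^r\det A\cdot\Lambda_{1/u}A^\vee$. Writing $\CV$ as a difference of two bundles of equal rank and using \eqref{eq:serre}, we obtain the identity of rational functions
\begin{equation}\label{eq:reflection}
e(u)\cdot\iota\bigl(e(1/u)\bigr)=\CD .
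\end{equation}

\subsection{Symmetric powers}
Let $C^{(n)}$ be the scheme of effective divisors of degree $n$, with universal divisor $D$. The next lemma is well known over $\BQ$. We need it in every characteristic; for the local computation in (i) compare \cite{LT}.

\begin{lem}\label{lem:sym}
Let $N$ be a line bundle on $C\times T$.
\begin{enumerate}
\item[(i)] Let $s:C^{(j)}\times C^{(n-j)}\to C^{(n)}$ send $(D_1,D_2)$ to $D_1+D_2$. Then $\Lambda^jN^{[D]}\cong s_*\det N^{[D_1]}$.
\item[(ii)] In $K(T)$ we have $\Lambda^n\RG(N)=\int_{C^{(n)}}\det N^{[D]}$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Restriction from $D$ to $D_1$ gives a map $\Lambda^jN^{[D]}\to s_*\det N^{[D_1]}$. Since $s$ is finite and flat of degree $\binom nj$, both sides are bundles of the same rank. So it suffices to check surjectivity at a geometric point $D$.

Embed the finite scheme $D$ into the affine line with coordinate $u$, and trivialize $N|_D$. The fiber $s^{-1}(D)=\Hilb^j(D)$ is then closed in $\Hilb^j(\mathbb A^1)$, which is the spectrum of the ring of symmetric polynomials. On $\Hilb^j(\mathbb A^1)$ the determinant bundle is generated by $1\wedge u\wedge\dots\wedge u^{j-1}$. The elements $u^{a_1}\wedge\dots\wedge u^{a_j}$ with $a_1<\dots<a_j$ map to this generator times the Schur polynomials. These span the symmetric polynomials, so our map is onto.

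(ii) Let $Z(N)=\sum_nu^n\int_{C^{(n)}}\det N^{[D]}$ and $Y=p+C^{(n-1)}\subset C^{(n)}$. We have $\det N(-p)^{[D]}=\det N^{[D]}\otimes\CO(-Y)$. On $Y$, where $D=p+D'$, the bundle $\det N^{[D]}$ restricts to $N_p\otimes\det N(-p)^{[D']}$. Thus
\[
Z(N)=(1+uN_p)\,Z(N(-p)).
\]
The series $\Lambda_u\RG(N)$ obeys the same recursion. To compare the two modulo a given power of $u$, we may therefore replace $N$ by $N(kp)$ with $k\gg0$. As $Y$ is relatively ample, all the higher cohomology involved then vanishes. It remains to see that on a geometric fiber the map $\Lambda^nH^0(N)\to H^0(\det N^{[D]})$ is bijective.

Pulling back to $C^n$ embeds the target into $H^0(N)^{\otimes n}$, and the composite map is antisymmetrization, which is injective. A tensor coming from the target is antisymmetric and vanishes on the diagonals of $C^n$. Expand it in a basis $s_i$ of $H^0(N)$. We claim that the coefficients with a repeated index vanish, so that the tensor is an antisymmetrization. This is clear unless the characteristic is two. In that case fix the indices in all slots but two. Vanishing on the diagonal reads $\sum a_{ii}s_i^2=0$, so $\sum\sqrt{a_{ii}}\,s_i=0$, and all $a_{ii}$ vanish.
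\end{proof}

\section{Hecke correspondences}\label{sec:hecke}

\subsection{Classes on the Picard stack}
\begin{defn}
A \emph{class of weight $a$ and degree $b$} is a rule $f$ which assigns an element $f(L)\in K(T)$ to each isomorphism class of line bundles $L$ of degree $b$ on $C\times T$. It must commute with pullback and satisfy $f(L\otimes\pi^*N)=N^af(L)$.
\end{defn}

Every such $L$ is isomorphic to $(\phi^*\CL)(bp)\otimes\pi^*L_p$ for a unique $\phi:T\to J$. So $f$ is equivalent to the element $v=f(\CL(bp))\in K(J)$, and we write $f=vx^ay^b$. All classes together form the group $\bK=K(J)[x^{\pm1},y^{\pm1}]$. Define two automorphisms of $\bK$ by
\[
F(vx^ay^b)=\Phi(v)\,x^by^{-a},\qquad G(vx^ay^b)=\CD v\,x^{a+b}y^b .
\]
Since $\RG(\CL\vt(bp))=\CV+b$, we have $(Gf)(L)=\CD(L)f(L)$.

\subsection{Tautological and Hecke operators}
Let $S$ be smooth and projective over $B$. Given $\beta\in K(S)$ and a line bundle $N$ of degree $n$ on $C\times S$, put
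\[
(Wf)(L)=\int_S\beta\,\langle L,N\rangle f(L),\qquad (Hf)(L)=\int_S\beta\,f(LN^{-1}).
\]
The operator $W$ raises the weight by $n$, and $H$ raises the degree by $n$.

\begin{lem}\label{lem:WH}
We have $FH=WF$.
\end{lem}
\begin{proof}
Write $N=N_0(np)\otimes\pi^*N_p$ and let $f=vx^ay^b$. Then $Hf$ is $x^ay^{b+n}$ times the class $\int_S\beta N_p^{-a}\,v(\CL N_0^{-1})$. By \eqref{eq:translation},
\[
FHf=x^{b+n}y^{-a}\int_S\beta N_p^{-a}\langle\CL,N_0\rangle\,\Phi(v).
\]
This equals $WFf$, because $\langle\CL(-ap),N\rangle=N_p^{-a}\langle\CL,N_0\rangle$.
\end{proof}

\subsection{The five-term relation}
For $n\geq0$ define operators on $\bK$ by
\[
(E_nf)(L)=\Lambda^n\RG(L\vt)\cdot f(L),\qquad E'_n=F^{-1}E_nF,\qquad E''_n=GE'_nG^{-1}.
\]
By Lemma~\ref{lem:sym}(ii) and \eqref{eq:eps}, $E_n$ is the operator $W$ for $S=C^{(n)}$, $\beta=\eps(D)$ and $N=\CO(D)$. Lemma~\ref{lem:WH} and \eqref{eq:eps} now give
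\begin{align*}
(E'_nf)(L)&=\int_{C^{(n)}}\eps(D)\,f(L(-D)),\\
(E''_nf)(L)&=\int_{C^{(n)}}\eps(D)^2\langle L,\CO(D)\rangle\,f(L(-D)).
\end{align*}

\begin{prop}\label{prop:five}
For all $i,n\geq0$ we have $E_iE'_n=\sum_{j=0}^{\min(i,n)}E'_{n-j}E''_jE_{i-j}$.
\end{prop}
\begin{proof}
On $C^{(n)}\times T$ we have $\RG(L\vt)=\RG(L\vt(-D))+(L\vt)^{[D]}$. Take the $i$-th exterior power and put $f_j=E_{i-j}f$. We find
\[
(E_iE'_nf)(L)=\sum_j\int_{C^{(n)}}\eps(D)\cdot\Lambda^j(L\vt)^{[D]}\cdot f_j(L(-D)).
\]
By Lemma~\ref{lem:sym}(i) and the projection formula, the $j$-th term is
\[
\int_{C^{(j)}\times C^{(n-j)}}\eps(D_1+D_2)\cdot\det(L\vt)^{[D_1]}\cdot f_j(L(-D_1-D_2)).
\]
By \eqref{eq:eps}, the integrand equals
\[
\eps(D_2)\cdot\eps(D_1)^2\langle L(-D_2),\CO(D_1)\rangle\cdot f_j\bigl(L(-D_2)(-D_1)\bigr).
\]
Integrating over $D_1$ and then over $D_2$ gives $(E'_{n-j}E''_jf_j)(L)$.
\end{proof}

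\section{The Cremona group}\label{sec:cremona}

\subsection{Semilinear operators}
A polynomial with coprime coefficients is not a zero divisor on $M[x,y]$ for any abelian group $M$, as one sees by reducing to $M=\BZ$ and to groups of prime order. Hence $M[x,y]$ embeds into $M\otimes R$. Every substitution used below is birational modulo each prime, and so defines an automorphism of $R$.

We work in the group $\Gamma=(\CA\otimes R)^\times\rtimes\Aut(R)$, which acts on $K(J)\otimes R$. We write its elements as $a\sigma$, and call $a$ the \emph{matrix} and $\sigma$ the \emph{substitution}. Line bundles from $B$ are central in $\Gamma$. The operators $F$ and $G$ belong to $\Gamma$, and we add one more element:
\begin{align*}
F&=\Phi\,\sigma_F,&\sigma_F&:(x,y)\mapsto(1/y,x),\\
G&=\CD\,\sigma_G,&\sigma_G&:(x,y)\mapsto(x,xy),\\
E&=e(x)\,\sigma_E,&\sigma_E&:(x,y)\mapsto(x,y(1+x)).
\end{align*}
Put $E^{(k)}=F^{-k}EF^k$, $E'=E^{(1)}$ and $E''=GE'G^{-1}$.

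\begin{prop}\label{prop:relations}
The following relations hold in $\Gamma$, with $c=\delta^2\lambda^{-2}$.
\begin{enumerate}
\item[(i)] $F^4=\lambda^{-2}$, $F^2G=GF^2$ and $(GF)^3=c$;
\item[(ii)] $GE=EG$ and $EE^{(2)}=E^{(2)}E=G$;
\item[(iii)] $EE'=E'E''E$.
\end{enumerate}
\end{prop}
\begin{proof}
The relations (i) hold for the substitutions by direct computation, and for the matrices by Proposition~\ref{prop:mukai}.

The element $E^{(2)}$ has matrix $\iota(e(1/x))$ and substitution $(x,y)\mapsto(x,xy/(1+x))$. So $E$, $E^{(2)}$ and $G$ all fix $x$ and multiply $y$ by a function of $x$. Their matrices are multiplication operators depending only on $x$. Hence they commute, and (ii) follows from \eqref{eq:reflection}.

The substitutions of $E'$ and $E''$ are
\[
(x,y)\mapsto\Bigl(\frac x{1+y},\,y\Bigr),\qquad (x,y)\mapsto\Bigl(\frac x{1+xy},\,y(1+xy)\Bigr).
\]
So both sides of (iii) have the substitution $(x,y)\mapsto(x/(1+y+xy),\,y(1+x))$. It remains to compare their values on $K(J)$.

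Let $R_0\subset R$ be obtained from $\BZ[x,y]$ by inverting the polynomials with constant term $1$. The matrices of $E$, $E'$, $E''$ lie in $\CA\otimes R_0$, and their substitutions multiply $x$ and $y$ by units of $R_0$. So these operators preserve $K(J)\otimes R_0$ and extend continuously to the larger group $K(J)[[x,y]]$. For all $a,b\in\BZ$ we have
\[
E(vx^ay^b)=\Lambda_x(\CV+b)\,vx^ay^b=\sum_nE_n(vx^ay^b)
\]
as a series in $x$. Conjugating by $F$ and $G$, we get $E'=\sum E'_n$ and $E''=\sum E''_n$ on monomials, as series in $y$ and in $xy$ respectively. Now (iii) is the sum of the identities of Proposition~\ref{prop:five}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:A}}
We use the following presentation, conjectured by Usnich.

\begin{thm}[Blanc {\cite[Thm.~2]{Bl}}]\label{thm:blanc}
The group of complex birational maps generated by
\[
I(x,y)=(1/y,x),\qquad Q(x,y)=(y/x,1/x),\qquad P(x,y)=(y,(1+y)/x)
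\]
has the defining relations $I^4=Q^3=[Q,I^2]=P^5=1$ and $PQP=I$.
\end{thm}

Passing from maps to substitutions reverses the order of composition, which does not affect these relations. So they also present $\Cr$. Define elements of $\Gamma$ by
\[
I=F,\qquad Q=(FG)^{-1},\qquad P=F^{-1}E=\Phi^{-1}e(y)\,\sigma_P .
\]
Their substitutions are given by the three formulas of Theorem~\ref{thm:blanc}. By Proposition~\ref{prop:relations}(i) we have $I^4=\lambda^{-2}$, $Q^3=c^{-1}$ and $[Q,I^2]=1$. By (ii),
\begin{equation}\label{eq:PQP}
PQP=F^{-1}EG^{-1}F^{-2}E=F^{-1}G^{-1}EE^{(2)}F^{-2}=F^{-3}=\lambda^2I .
\end{equation}

It remains to compute $P^5$. Put $G'=F^{-1}GF$, so that $G'=E'E^{(3)}=E^{(3)}E'$ by (ii). From (i) we get
\[
G'GF^{-1}=cF^{-4}G^{-1},\qquad GG'=cF^{-3}G^{-1}.
\]
The first of these elements commutes with $E$. Since $E''$ is the conjugate of $E$ by $GF^{-1}$, it follows that $G'E''=EG'$. Using $E^{(k+4)}=E^{(k)}$ and then (iii), we find
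\begin{align*}
P^5F^5&=E'E^{(2)}E^{(3)}\cdot EE'=E'E^{(2)}E^{(3)}\cdot E'E''E\\
&=E'E^{(2)}G'E''E=E'E^{(2)}EG'E=E'GG'E\\
&=c\,E'F^{-3}EG^{-1}=c\,E'E^{(3)}F^{-3}G^{-1}=c\,G'F^{-3}G^{-1}=cF^{-3}.
\end{align*}
Thus
\begin{equation}\label{eq:P5}
P^5=cF^{-8}=\delta^2\lambda^2 .
\end{equation}
By Theorem~\ref{thm:blanc} we obtain a homomorphism $\Cr\to\Gamma/\Pic(B)$ which lifts the inclusion $\Cr\subset\Aut(R)$. The matrix of $P^5$ is $\Phi^{-1}e(x_2)\cdots\Phi^{-1}e(x_6)$, and applying $\sigma_P^{-1}$ to it gives \eqref{eq:main}. \qed

\section{Degeneration and $\CH_{2m}$}\label{sec:degeneration}

\subsection{Length one operators}
We now consider classes which are functions of an $m$-tuple $L=(L_1,\dots,L_m)$ of line bundles. They form the group $K(J^m)\otimes\BZ[\BZ^{2m}]$. We write $X^v$ for the monomial of weight $a$ and degree $b$, where $v=(a,b)\in\BZ^m\times\BZ^m$. Put $(v|v')=a\cdot b'-a'\cdot b$. The bracket on $\BF$ is $\{X^v,X^{v'}\}=(v|v')X^{v+v'}$. For $\alpha\in K(C)$ set
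\[
(T_v(\alpha)f)(L)=\int_{q\in C}\alpha\,\vt_q^{1+a\cdot b}\,L_q^a\,f(L(-bq)),
\]
where $L_q^a=\bigotimes_i(L_i)_q^{a_i}$ and $L(-bq)=(L_i(-b_iq))_i$. Note that $T_v(\CO_p)$ is multiplication by $X^v$. For $n\geq 0$ let $[n]=\vt^{n-1}+\vt^{n-3}+\dots+\vt^{1-n}$ and $[-n]=-[n]$.

\begin{prop}\label{prop:sine}
With $n=(v|v')$, we have $[T_v(\alpha),T_{v'}(\alpha')]=T_{v+v'}([n]\alpha\alpha')$.
\end{prop}
\begin{proof}
Let $\Delta\subset C\times C$ be the diagonal. Both compositions are integrals over $(q,q')\in C\times C$ of the class
\[
\alpha_q\alpha'_{q'}\,\vt_q^{1+a\cdot b}\vt_{q'}^{1+a'\cdot b'}L_q^aL_{q'}^{a'}\,f(L(-bq-b'q')),
\]
multiplied by $\CO(-(a'\cdot b)\Delta)$ for $T_vT_{v'}$ and by $\CO(-(a\cdot b')\Delta)$ for $T_{v'}T_v$. We have $\CO(-k\Delta)-\CO(-(k+1)\Delta)=\Delta_*\vt^{2k}$. So the difference of the two factors is $\Delta_*(\vt^{a\cdot b'+a'\cdot b-1}[n])$, and the claim follows from the projection formula.
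\end{proof}

\subsection{Polynomiality}
For the rest of this section we assume \eqref{eq:flat} and take rational coefficients. Then $(\vt-1)^2=0$, so $[n]=n$. Put $\ell_i=c_1(\CL_i)$, where $\CL_i$ is the universal bundle on the $i$-th factor of $J^m$. By Grothendieck--Riemann--Roch,
\begin{equation}\label{eq:GRR}
\ch\RG(\CL^a\vt)=\pi_*e^{a\cdot\ell},\qquad \ch(\pi_*\omega)=g .
\end{equation}
In particular $\delta=\lambda=1$ and the Todd class of $J/B$ is trivial. So the Chern character identifies the convolution ring $\CA_m=K(J^m\times J^m)_\BQ$ with the ring of relative Chow correspondences.

Write $T_v=T_v(1)$. Proposition~\ref{prop:sine} gives $[T_v,X^{v'}]=(v|v')X^{v+v'}$. Hence
\[
T_v=X^v(\partial_v+A(v)),\qquad\text{where }\partial_vX^{v'}=(v|v')X^{v'}\text{ and }A(v)\in\CA_m .
\]
Let $\Phi$ now denote the Fourier transform of $J^m$. By \eqref{eq:translation},
\[
A(a,b)=\int_{q\in C}\vt_q^{1+a\cdot b}\,\CL_q^a\,\Phi^{-1}\CL_q^b\,\Phi .
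\]
Classes of line bundles are unipotent, so $A(v)$ is a polynomial in $v$. We have $A(a,0)=\RG(\CL^a\vt)$ and $A(0,b)=\Phi^{-1}A(b,0)\Phi$. By \eqref{eq:GRR}, the polynomial $A$ has no constant or linear terms. The relation $[T_v,T_{v'}]=(v|v')T_{v+v'}$ becomes
\begin{equation}\label{eq:jets}
[A(v),A(v')]=(v|v')\bigl(A(v+v')-A(v)-A(v')\bigr).
\end{equation}

Identify $\CH_{2m}^+$ with the polynomials in $z=(z_1,\dots,z_{2m})$ of order at least two, with the bracket determined by $\{v\cdot z,v'\cdot z\}=(v|v')$. Define a linear map $\rho:\CH^+_{2m}\to\CA_m$ by comparing Taylor coefficients in $v$ in
\[
\rho(e^{v\cdot z}-1-v\cdot z)=A(v).
\]
The series $e^{v\cdot z}-1-v\cdot z$ also satisfy \eqref{eq:jets}, so $\rho$ is a homomorphism of Lie algebras. It kills all monomials of large degree.

\subsection{Integration}
Let $\bG=\Sp_{2m}\ltimes\mathbf U$ be the proalgebraic group of continuous Poisson automorphisms of $\BQ[[z]]$, with $\mathbf U$ prounipotent. The map $h\mapsto\{h,\cdot\}$ identifies the completion of $\CH_{2m}^+$ with its Lie algebra.

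\begin{lem}
The image of $\rho$ generates a finite-dimensional subalgebra of $\CA_m$, and $\rho$ integrates to a homomorphism from $\bG$ to the units of this subalgebra.
\end{lem}
\begin{proof}
Suppose that $h$ involves only $z_1,\dots,z_m$, or only $z_{m+1},\dots,z_{2m}$. Then $\rho(h)$ is multiplication by a class of positive codimension, or the Fourier conjugate of one, so it is nilpotent. The quadratic $h$ of these two kinds generate $\mathfrak{sp}_{2m}$. For such $h$, the map $\rho$ intertwines $\exp(\ad h)$ with conjugation by $\exp\rho(h)$.

The forms of degree $k$ are an irreducible $\mathfrak{sp}_{2m}$-module containing $z_1^k$. Hence they are spanned by elements with nilpotent image. The Poincar\'e--Birkhoff--Witt theorem now gives finite-dimensionality. The ideal $\mathfrak u$ of polynomials of order at least three equals $[\mathfrak{sp}_{2m},\mathfrak u]$, so it acts nilpotently on this subalgebra. Since $\Sp_{2m}$ is simply connected, $\rho$ integrates.
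\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $X_1,\dots,X_{2m}$ be the coordinates of the torus. Let $\tau:\BF\to\BF[[z]]$ be the Taylor expansion $X_i\mapsto X_ie^{z_i}$. It respects the brackets, where the bracket on $\BF[[z]]$ is $\BF$-linear. For a Poisson automorphism $\sigma$ of $\BF$, the formula
\[
j(\sigma):z_i\mapsto\log\bigl(\tau(\sigma X_i)/\sigma X_i\bigr)
\]
therefore defines an element $j(\sigma)\in\bG(\BF)$. It is characterized by $\tau\sigma=j(\sigma)\sigma\tau$, where $\sigma$ acts on $\BF[[z]]$ through the coefficients. It follows that $\sigma\mapsto j(\sigma)\sigma$ is a homomorphism. Hence $\widehat\sigma=\rho(j(\sigma))\,\sigma$ defines the required action.

Let $m=1$. We must show that $E$, $G$ and $F$ are of the form $\widehat\sigma$. If $\sigma$ is $(x,y)\mapsto(x,yf(x))$, then $j(\sigma)=\exp\{h,\cdot\}$, where $h=h(z_1)$ has derivative $\log(f(xe^{z_1})/f(x))$. By \eqref{eq:GRR}, the matrix of $\widehat\sigma$ is multiplication by the class with Chern character $\exp\pi_*h(\ell)$.

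For $f=x$ this is $\exp(\pi_*\ell^2/2)=\ch\CD$. For $f=1+x$ it is
\[
\exp\sum_{k\geq1}\frac{(-1)^{k-1}x^k}{k^2}\,\pi_*e^{k\ell}
=\ch\exp\sum_{k\geq1}\frac{(-1)^{k-1}x^k}{k}\,\psi^k\CV=\ch e(x),
\]
where $\psi^k$ are the Adams operations. Thus $G=\widehat\sigma_G$ and $E=\widehat\sigma_E$.

The element $G'=F^{-1}GF$ has the substitution $(x,y)\mapsto(x/y,y)$, whose jet is $\exp\{z_2^2/2,\cdot\}$. Its matrix is $\Phi^{-1}\CD\Phi=\exp\rho(z_2^2/2)$. So $G'$ is of the form $\widehat\sigma$ as well. Finally $F=GG'G$ by Proposition~\ref{prop:relations}(i), since $\delta=\lambda=1$.
\end{proof}

\section{The integral Lefschetz decomposition}\label{sec:lefschetz}

We return to a general base and integer coefficients. We enlarge $R$ by two variables $t,t'$, again inverting all polynomials with coprime coefficients. Let $\tau_{a,b}\in\Gamma$ have matrix $1$ and substitution $(x,y)\mapsto(ax,by)$.

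\subsection{A torus and its Weyl element}
The element $\tau_{1,1/t}$ commutes with $E$, so $P\tau_{1,1/t}P^{-1}=F^{-1}\tau_{1,1/t}F=\tau_{t,1}$. By \eqref{eq:P5} and \eqref{eq:PQP}, each of the following elements has two expressions:
\begin{equation}\label{eq:two}
\mathbf h_t=P^2\tau_{t,1}P^{-2}=P^{-2}\tau_{1,1/t}P^2,\qquad
\mathbf w=P^2IP^2=\delta^4\lambda^2\,P^{-2}QP^{-2}.
\end{equation}
We have $\mathbf h_t\mathbf h_{t'}=\mathbf h_{tt'}$. Since $I\tau_{1,1/t}I^{-1}=\tau_{1/t,1}$, we also have $\mathbf w\mathbf h_t\mathbf w^{-1}=\mathbf h_{1/t}$.

We use $x_3,x_5$ as coordinates. By \eqref{eq:recurrence},
\[
x_4=x_3x_5-1,\qquad x_1=(1+x_5)/x_4,\qquad x_2=(1+x_3)/x_4 .
\]
The substitutions of $\mathbf h_t$ and $\mathbf w$ are
\[
(x_3,x_5)\mapsto(tx_3,t^{-1}x_5),\qquad (x_3,x_5)\mapsto(x_5/x_4,x_3).
\]
Let $O\subset R$ be obtained from $\BZ[t^{\pm1},t'^{\pm1}][x_3,x_5]$ by inverting the polynomials whose constant term is a unit. Then $x_1,x_2,x_4$ are units of $O$. Both substitutions are automorphisms of $O$ which preserve the ideal $(x_3,x_5)$.

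The next argument is the one behind the Laurent phenomenon for cluster algebras \cite{BFZ}.

\begin{lem}\label{lem:regular}
The matrices of $\mathbf h_t$ and $\mathbf w$ are units of $\CA\otimes O$.
\end{lem}
\begin{proof}
The matrices of $P^2$ and $P^{-2}$ are
\[
M_+=\Phi^{-1}e(x_2)\Phi^{-1}e(x_3),\qquad M_-=\bigl(\Phi^{-1}e(x_5)\Phi^{-1}e(x_1)\bigr)^{-1}.
\]
As $1+x_2=x_1x_3$ and $1+x_1=x_2x_5$, the matrix $M_+$ is a unit over $O[1/x_3]$, and $M_-$ is a unit over $O[1/x_5]$.

Let $\sigma$ be the substitution of the element under consideration. By \eqref{eq:two}, the matrix of $\mathbf h_t$ is
\[
M_+\sigma(M_+)^{-1}=M_-\sigma(M_-)^{-1},
\]
and here $\sigma$ preserves each of the rings $O[1/x_3]$, $O[1/x_5]$. The matrix of $\mathbf w$ is
\[
M_+\Phi\,\sigma(M_-)^{-1}=\delta^4\lambda^2M_-(\Phi\CD)^{-1}\sigma(M_+)^{-1},
\]
and here $\sigma$ exchanges these rings. In both cases the matrix and its inverse lie in
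\[
(\CA\otimes O[1/x_3])\cap(\CA\otimes O[1/x_5])=\CA\otimes O .
\]
The last equality holds for polynomials by inspection of monomials, and it is preserved by localization.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}
By Lemma~\ref{lem:regular} we may evaluate the matrices at $x_3=x_5=0$, that is, at $x=y=-1$. The substitutions fix this point, so evaluation respects products. Write $\sum_k\pi_kt^k\in\CA[t^{\pm1}]$ and $w\in\CA^\times$ for the values of $\mathbf h_t$ and $\mathbf w$.

The relation $\mathbf h_t\mathbf h_{t'}=\mathbf h_{tt'}$ says that the $\pi_k$ are orthogonal idempotents. Their sum is an invertible idempotent, so it equals $1$. The relation $\mathbf w\mathbf h_t\mathbf w^{-1}=\mathbf h_{1/t}$ gives $w\pi_kw^{-1}=\pi_{-k}$.

Now assume \eqref{eq:flat}. The substitution of $\tau_{t,1}$ has trivial jet. So by Theorem~\ref{thm:C} we have $\sum\pi_kt^k=\rho(\chi(t))$, where $\chi(t)\in\bG$ is the jet of the substitution of $\mathbf h_t$ at its fixed point. In the coordinates $x=-e^{z_1}$, $y=-e^{z_2}$ we have $x_5=z_1+\cdots$ and $x_3=z_2+\cdots$. Hence the cocharacter $\chi$ has linear part $(z_1,z_2)\mapsto(t^{-1}z_1,tz_2)$.

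In the finite-dimensional quotient of $\bG$ through which $\rho$ factors, $\chi$ is conjugate to its linear part by a rational point of the unipotent radical. The linear part has Hamiltonian $z_1z_2$. So the $\pi_k$ are simultaneously conjugate to the projectors onto the eigenspaces of $\rho(z_1z_2)$, with $\pi_k$ corresponding to the eigenvalue $k$.

Let $\theta=-\pi_*\ell^2/2$ be the symmetric theta class. Then $\rho(z_1^2/2)=-\theta$, and $\rho(z_2^2/2)=-\Phi^{-1}\theta\Phi$ is the dual Lefschetz operator $\theta^\vee$. By K\"unnemann's theorem \cite{Ku}, we have $[\theta,\theta^\vee]=\sum_i(i-g)p_i$, where $p_i$ is the Deninger--Murre projector \cite{DM} onto $h^i(J)$. Therefore
\[
\rho(z_1z_2)=[\rho(z_1^2/2),\rho(z_2^2/2)]=\sum_i(g-i)\,p_i ,
\]
and $\pi_k$ is conjugate to $p_{g-k}$. \qed

\end{document}
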